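# Birational aspects of full exceptional sequences on (noncommutative) surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the existence of a full exceptional sequence is already obstructed at the generic point of a surface. If a proper dg category with such a sequence contains a Brauer-twisted affine surface as an open part, then the twisted surface has negative Kodaira dimension. Nothing is assumed about the category away from this open part, and the characteristic is arbitrary. In particular, no noncommutative modification along curves gives a non-ruled surface a full exceptional sequence, and Orlov's rationality conjecture holds for surfaces over every perfect field.

## 1. Introduction

In [Per18], Perling attaches a toric surface to every numerically exceptional sequence of maximal length on a numerically rational surface. His construction uses only Riemann–Roch, so it cannot tell a rational surface from a Barlow surface. He leaves open whether a *full* exceptional sequence forces rationality, a statement known as Orlov's conjecture.

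The conjecture fails in dimension at least four [LZZ26]. For complex surfaces, the literature covers strong sequences of line bundles [BS17], arbitrary sequences of line bundles [LZ26a], and sequences which have at most three blocks or at most one member that is not a line bundle [LZ26b].

These arguments use the global geometry of the surface. One might expect this to be unavoidable, since by Efimov [Efi23] the derived category of a Barlow surface does embed into a category with a full exceptional sequence. In this article we show that the obstruction is nevertheless visible on an arbitrarily small open subset.

**Definition.** Let $U$ be a smooth irreducible affine surface over an algebraically closed field $k$. Let $\mathcal A$ be an Azumaya algebra on $U$ whose class $\alpha$ has order invertible in $k$. A *model* of $(U,\alpha)$ is a proper pretriangulated dg category $\mathcal T$ with a dg functor $j:\mathcal T\to D^b(U,\mathcal A)$ such that every simple module $\mathcal O_x$, $x\in U$, lifts to an object $\mathcal O_x\in\mathcal T$ for which
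$$\operatorname{Hom}^*(T,\mathcal O_x)\to\operatorname{Hom}^*(jT,\mathcal O_x),\qquad \operatorname{Hom}^*(\mathcal O_x,T)\to\operatorname{Hom}^*(\mathcal O_x,jT)$$
are bijective for all $T\in\mathcal T$.

Examples are the derived categories of smooth projective surfaces, of twisted projective orbifold surfaces, and of orders of finite global dimension on projective surfaces. We may also glue to these any proper dg category along objects supported on curves. Thus a model need not be two-dimensional in any homological sense.

For a smooth projective surface $X$ birational to $U$, put $\Delta_X=\sum_D(1-1/e_D)D$, where $e_D$ is the order of the residue of $\alpha$ along the curve $D$. As in the birational theory of orders [CI05], we write $\kappa(U,\alpha)=-\infty$ if $K_X+\Delta_X$ is not pseudo-effective for some $X$. Our main result is the following.

**Theorem (7.1).** *If $(U,\alpha)$ has a model with a full exceptional sequence, then $\kappa(U,\alpha)=-\infty$. In particular, $U$ is birationally ruled.*

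**Corollary (7.2).** *A smooth projective surface over a perfect field which has a full exceptional sequence is rational.*

In positive characteristic this excludes, among others, the unirational surfaces of general type. So it would not suffice to produce rational curves. We produce moving curves of negative canonical degree instead.

To explain how, consider $\mathcal O(-2),\mathcal O(-1),\mathcal O$ on $\mathbb P^2$. The sequence builds up $\mathcal O_y$ step by step, and torsion first appears in the cokernel of $\mathcal O(-1)^2\to\mathcal O$. Square matrices of the morphisms used in this step have cokernels $F,F'$ on moving curves. Every local extension of $F'$ by $F$ is again given by such a matrix. By Riemann–Roch on the curves, this last fact forces $K\cdot C<0$.

In general the members of the sequence are arbitrary complexes, of which we only see the restrictions to $U$. We proceed as follows.

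1. We locate the step at which torsion appears and filter it by a rank function.
2. If the rank drops along a curve through $y$, these curves form a pencil. We construct a maximal order without first cohomology on its generic member.
3. Otherwise we use many points $y$ at once and obtain a two-parameter family of stable Kronecker modules. Semistable reduction compactifies this family, and the argument for $\mathbb P^2$ applies.

Projections of skyscraper sheaves have been used to study semiorthogonal decompositions by Kawatani and Okawa [KO15] and by Pirozhkov [Pir23]. The principal parts in step 2 are in the spirit of Polishchuk's construction of $r$-matrices [Pol02]. The semistable reduction in step 3 is Langton's method [Lan75].

**Overview.** Section 2 fixes conventions. Step 1 is carried out in Section 3, step 2 in Section 4, and step 3 in Sections 5 and 6. Section 7 contains the main theorem, and Section 8 discusses its limits. Facts on Kronecker modules are collected in an appendix.

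## 2. Some generalities

**2.1 (Standing conventions).** We fix a model $(\mathcal T,j)$ with a full exceptional sequence $E_1,\dots,E_m$. Shrinking $U$ preserves models, and we do so freely.

Sheaves on $U$ are $\mathcal A$-modules, their duals are $\mathcal A^{\rm op}$-modules, and sheaves on $U\times U$ are $\mathcal A\boxtimes\mathcal A^{\rm op}$-modules. We regard geometric fibres as vector spaces by Morita equivalence, and count ranks accordingly. The reader who is only interested in ordinary surfaces may take $\mathcal A=\mathcal O_U$.

**2.2.** Complexes with finite length cohomology lift to $\mathcal T$, and morphisms to and from them can be computed on $U$. The category $\mathcal T^{\rm op}$ with the functor $T\mapsto(jT)^\vee$ is a model of $(U,-\alpha)$. We denote this functor by $j$ as well.

Our model stays a model after any extension of the ground field. Indeed, since $\mathcal T$ has a full exceptional sequence, $\operatorname{Hom}(j-,\mathcal O_x)$ and $\operatorname{Hom}(\mathcal O_x,j-)$ are represented by objects $j^R\mathcal O_x$ and $j^L\mathcal O_x$. The definition says that $jj^R\mathcal O_x\to\mathcal O_x$ and the resulting map $j^L\mathcal O_x\to j^R\mathcal O_x$ are invertible. These are the fibres of morphisms of perfect families over $U$, so they are invertible at all field-valued points.

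**Definition 2.3.** A *point class* at $p\in U$ is a morphism $P'\to P[1]$ in $\mathcal T$ which factors through a finite length complex supported at $p$.

A point class vanishes on $U\setminus\{p\}$. Point classes will be our only link between $U$ and the rest of $\mathcal T$.

**Lemma 2.4.** *Suppose that over the local ring at $p$ the complexes $jP'$ and $jP$ have direct summands $F'$ and $F$ whose supports meet only in $p$. Then every element of $\mathcal Ext^1(F',F)_p$ is the germ of a point class.*

*Proof.* The summand $R\mathcal Hom(F',F)_p$ of $R\mathcal Hom(jP',jP)_p$ has finite length. So the element lifts to local cohomology, which is $\varinjlim_l\operatorname{Hom}(jP'\otimes^L\mathcal O/\mathfrak m_p^l,\,jP[1])$. Now apply 2.2. ∎

**2.5.** We recall the local structure of maximal orders [Rei75, CI05]. Consider a central simple algebra of degree $r$ whose class has order prime to the characteristic, and a discrete valuation at which the residue has order $e$.

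A maximal order $\Lambda$ is étale locally the hereditary order with $e$ diagonal blocks of size $r/e$. Any two $\Lambda$-lattices of the same rank are isomorphic. The reduced trace embeds $\Lambda$ into $\Lambda^\vee$, and the quotient has $e-1$ layers isomorphic to $\Lambda/\operatorname{rad}\Lambda$.

## 3. Approximating the diagonal

**3.1.** Fix $i$, and put $E=E_i$ and $\mathcal B=\langle E_{i+1},\dots,E_m\rangle$. For $y\in U$ there is a triangle
$$Q_y\to u_y\to\mathcal O_y,\qquad u_y\in\mathcal B,\quad \operatorname{Hom}^*(\mathcal B,Q_y)=0.$$
Let $E'\to E$ be the right mutation through $\mathcal B$, so that its cone lies in $\mathcal B$ and $\operatorname{Hom}^*(E',\mathcal B)=0$. Then $\operatorname{Hom}^*(E,Q_y)$ is the fibre $V_y$ of $V=(jE')^\vee[-1]$. After shrinking $U$, we have $jE=\bigoplus E^l[-l]$ and $V=\bigoplus V^l[-l]$ with locally free terms.

Let $\mathcal U_{i+1}=j\otimes^L_{\mathcal B}j^\vee$ be the two-sided bar construction. It is a perfect complex on $U\times U$ with an evaluation map $\lambda$ to the sheaf of the diagonal $\mathfrak d$. On $U\times\{y\}$ this map is the image of $u_y\to\mathcal O_y$. Comparing the projections to $\mathcal B$ and to $\langle E,\mathcal B\rangle$ gives a triangle
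$$jE\boxtimes V\to\mathcal U_{i+1}\to\mathcal U_i,$$
whose first map restricts on $U\times\{y\}$ to the image of $V_y\otimes E\to u_y$.

This construction is symmetric. On $\{x\}\times U$ it gives the same data for $\mathcal T^{\rm op}$, with the roles of $jE$ and $V$ exchanged.

**3.2.** Consider the cokernels of $\bigoplus_{l<d}E^l\boxtimes V^{-l}\to H^0(\mathcal U_{i+1})$. For $d\ll0$ the cokernel is $H^0(\mathcal U_{i+1})$. For $d\gg0$ it is a subsheaf of $H^0(\mathcal U_i)$ with torsion free quotient.

We have $\mathcal U_{m+1}=0$, and $\mathcal U_1$ is the diagonal by fullness. Hence, as $i$ decreases and $d$ increases, there is a step at which $\lambda$ becomes nonzero on the torsion subsheaf. We fix this $i$ and shift $E$ so that the step adds the term $l=0$. Put
$$\mathcal N=\operatorname{coker}\Big(\bigoplus_{l<0}E^l\boxtimes V^{-l}\to H^0(\mathcal U_{i+1})\Big),\qquad \beta:E^0\boxtimes V^0\to\mathcal N.$$
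For $G\subset E^0$, let $\mathcal J(G)\subset\mathcal N$ consist of the sections which generically lie in $\beta(G\boxtimes V^0)$. Our choice means that
$$\lambda(\mathcal J(0))=0,\qquad\lambda(\mathcal J(E^0))\neq0.\tag{1}$$

For a finite direct sum $Z$ of objects $\mathcal O_y$, define $u_Z,Q_Z,V_Z$ additively. For a map $f:W\to V_Z$ of finite-dimensional graded spaces, put $P(f)=\operatorname{cone}(W\otimes E\to u_Z)$.

**Lemma 3.3.** *Let $f:W\to V_Z$ and $f':W'\to V_{Z'}$ be such that there is no nonzero graded map $W'\to(\ker f)[1]$. Then every point class $P(f')\to P(f)[1]$ at $p\notin\operatorname{supp}Z$ has the form*
$$P(f')\to W'\otimes E[1]\xrightarrow{\,g\,}u_Z[1]\to P(f)[1]$$
*for a graded map $g:W'\to V_Z$. This morphism depends only on the induced map $W'\to\operatorname{coker}f$.*

*Proof.* There is a triangle $P^\circ\to P(f)\to Z$ with $P^\circ=\operatorname{cone}(W\otimes E\to Q_Z)$. As $p\notin\operatorname{supp}Z$, the point class lifts to $P^\circ[1]$. Since $\operatorname{Hom}^*(\mathcal B,P^\circ)=0$, we have
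$$\operatorname{Hom}(P(f'),P^\circ[1])=\operatorname{Hom}(W'\otimes E,P^\circ).$$
Finally, $\operatorname{Hom}^*(E,P^\circ)$ is an extension of $(\ker f)[1]$ by $\operatorname{coker}f$. ∎

**3.4.** For geometric points $x,y$ and a subspace $G\subset E^0_x$, let $d_{x,y}(G)$ be the dimension of $\beta(G\otimes V^0_y)$ in the fibre $\mathcal N(x,y)$. Let $d_x(G)$ be its value for general $y$. Both functions are submodular:
$$d(G+G')+d(G\cap G')\le d(G)+d(G').$$

Take $x$ generic and consider the lower convex hull of the points $(\dim G,d_x(G))$. By submodularity, the subspaces lying on a given edge form a lattice on which $d_x$ is modular, and each vertex comes from a unique subspace. Choosing maximal chains in these lattices gives
$$0=G_0\subset G_1\subset\dots\subset G_s=E^0_x.$$
After shrinking $U$, the $G_l$ are subbundles on a smooth finite flat cover $U'\to U$ which splits $\alpha$. We pull back $\mathcal N$ and $\lambda$ to $U'\times U$, and write $\mathfrak d'$ for the graph of $U'\to U$.

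By (1) there is an index $h$ with
$$\lambda(\mathcal J(G_{h-1}))=0,\qquad\lambda(\mathcal J(G_h))\neq0.\tag{2}$$
Let $t$ be the slope of the edge containing this step. Then $t>0$, because the two sheaves $\mathcal J$ differ.

We call $G\subset E^0_x$ *extremal* if it minimizes $d_x(G)-t\dim G$. By constructibility we may assume that the minimum $\mu$ is the same for all $x\in U'$, and that the $G_l$ on our edge always form a maximal chain of extremal subspaces.

We call $(x,y)\in U'\times U$ *good* if $\mathcal N$ is locally free there and $d_{x,y}=d_x$ on the members of this chain. The good pairs form a dense open set.

**Lemma 3.5.** *If $(x,y)$ is good, then $d_{x,y}(G)=d_x(G)$ for every extremal $G$.*

*Proof.* Semicontinuity gives $d_{x,y}\le d_x$. Put $\phi=d_{x,y}-t\dim$. For consecutive members of the chain, submodularity gives
$$\phi(G\cap G_l)-\phi(G\cap G_{l-1})\ge\phi\big((G\cap G_l)+G_{l-1}\big)-\phi(G_{l-1}).$$
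The space $(G\cap G_l)+G_{l-1}$ is extremal, so it equals $G_{l-1}$ or $G_l$. Hence the right hand side is zero. Summing over the chain yields $\phi(G)\ge\mu$. ∎

**Definition 3.6.** We are in the *degenerate case* if the pairs which are not good contain a prime divisor through $\mathfrak d'$. Otherwise we are in the *nondegenerate case*.

## 4. The degenerate case

In this section we assume that such a divisor exists, and we denote its image in $U\times U$ by $\mathcal C$. It contains $\mathfrak d$ and therefore dominates both factors. We work in $\mathcal T^{\rm op}$, over a large algebraically closed extension of $k$.

**4.1.** Let $x$ be a generic point and $C_x\subset U$ the fibre of $\mathcal C$. We choose a subspace $G_x\subset E^0_x$ as follows. If $\mathcal N$ has torsion along $\mathcal C$, put $G_x=0$. Otherwise consider
$$\varepsilon(G)=\sum_z\big(d_x(G)-d_{x,z}(G)\big),$$
where $z$ runs through the generic points of $C_x$. This function is supermodular on the lattice of extremal subspaces and has a positive maximum there. Let $G_x$ be the smallest extremal subspace at which the maximum is attained.

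Let $P_x\in\mathcal T^{\rm op}$ be the cone attached in 3.2 to the inclusion $E_x^{<0}\oplus G_x\subset (jE)_x$. The sheaf $H^0(jP_x)$ contains $\mathcal N|_{\{x\}\times U}/\beta(G_x\otimes V^0)$. So it has torsion along a component of $C_x$. As $G_x$ is canonical, it has torsion along every component.

**Lemma 4.2.** *Assume that $x'=x$, or that $(x,x')$ is generic in $U\times U$. Then every point class $P_{x'}\to P_x[1]$ at $p\ne x$ vanishes.*

*Proof.* By Lemma 3.3 the class is given by a linear map $\delta:G_{x'}\to E^0_x/G_x$. There is nothing to prove if $G_x=0$, so we are in the second case of 4.1. Write $H'=\ker\delta$ and $H/G_x=\operatorname{im}\delta$.

Let $z$ be a point of codimension at most one. The class vanishes on derived fibres at $z$, and the fibre of $H^0$ of a complex embeds into $H^0$ of its derived fibre there. Hence
$$\delta\otimes1\ \text{ maps }\ \ker\big(G_{x'}\otimes V^0_z\to\mathcal N(x',z)\big)\ \text{ to zero in }\ \mathcal N(x,z)/\beta(G_x\otimes V^0_z).\tag{3}$$
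Thus $\delta$ induces a surjection of $\beta(G_{x'}\otimes V^0_z)/\beta(H'\otimes V^0_z)$ onto $\beta(H\otimes V^0_z)/\beta(G_x\otimes V^0_z)$, and
$$d_{x,z}(H)-d_{x,z}(G_x)\le d_{x',z}(G_{x'})-d_{x',z}(H').\tag{4}$$

First take $z$ generic. Since $\dim H/G_x=\dim G_{x'}/H'$, the extremality of $G_x$ and $G_{x'}$ shows that $H$ and $H'$ are extremal and that (4) is an equality.

Now let $z$ run through the generic points of $C_{x'}$, and subtract (4) from this equality. If $x'=x$, we obtain $\varepsilon(H)+\varepsilon(H')\ge2\varepsilon(G_x)$. If $(x,x')$ is generic, then so is $(x,z)$, and by Lemma 3.5 we obtain $\varepsilon(H')\ge\varepsilon(G_{x'})$. In both cases $H'$ maximizes $\varepsilon$. So $H'=G_{x'}$ and $\delta=0$. ∎

**Lemma 4.3.** *There is a rational map $\pi:U\dashrightarrow B$ to a curve, with $k(U)/k(B)$ regular, such that $C_x$ is the fibre of $\pi$ through $x$.*

*Proof.* Let $p$ be generic in $U$, and let $x,x'$ be independent generic points of components of $\{x: p\in C_x\}$.

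Suppose that $p$ is isolated in $C_x\cap C_{x'}$. Then $p$ is algebraic over $k(x,x')$, so $(x,x')$ is generic. Moreover, $p$ is a generic point on each of the two curves. Near $p$, the torsion sheaves along these curves are therefore direct summands of $jP_x$ and $jP_{x'}$ of projective dimension one. Their $\mathcal Ext^1$ at $p$ is nonzero, which contradicts Lemmas 2.4 and 4.2.

Hence the component of $C_x$ through $p$ is independent of $x$. It is then fixed by all automorphisms over $k(p)$, so a power of its normalized equation has coefficients in $k(p)=k(U)$. These coefficients are algebraic over $k(x)$ and not all constant. They generate a field of transcendence degree one, whose algebraic closure in $k(U)$ we call $k(B)$.

The extension $k(U)/k(B)$ is regular by Mac Lane's theorem, and our component is the fibre of $\pi$ through $p$. So $\mathcal C$ is generically the preimage of a prime divisor in $U\times B$. Since $\mathcal C\supset\mathfrak d$, this divisor is the graph of $\pi$. ∎

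**Proposition 4.4.** *Let $X$ be a smooth projective surface birational to $U$ on which $\pi$ is a morphism. Then $K_X+\Delta_X$ has negative degree on the fibres of $\pi$.*

*Proof.* Let $L_0\supset k(x)$ be the function field of the Severi–Brauer variety of $\alpha$. Consider the determinantal scheme of subspaces of dimension $\dim G_x$ whose ranks, generically and along $C_x$, are at most those of $G_x$. It is defined over $L_0$, and $G_x$ is its only point. Its tangent vectors satisfy (3), so they vanish by the proof of Lemma 4.2. Hence $G_x$ and $P=P_x$ are defined over $L_0$.

Let $\Phi$ be the generic fibre of $\pi$, base changed to $L_0$. It is a regular, geometrically integral projective curve which compactifies $C_x$. Let $\tau$ be a local equation of $C_x$, let $F$ be the torsion of $H^0(jP)$ along it, and let $n$ be minimal with $\tau^nF=0$.

Choose a smooth dense open $\Phi^\circ\subset C_x\setminus\{x\}$ along which $F$ is a direct summand of $jP$, and is a sum of projective modules over the quotients $\mathcal A^{\rm op}/\tau^l$. Then $\Lambda^\circ=\mathcal End(\tau^{n-1}F)$ is an Azumaya algebra on $\Phi^\circ$ of class $\pm\alpha$, and $\mathcal End(F)$ surjects onto it. Put $\Sigma=\Phi\setminus\Phi^\circ$.

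We now pass to $L=L_0(p_1,p_2,\dots)$, where the $p_i$ are independent generic points of $\Phi$. Let $\mathcal S$ be the generic fibre of $\Lambda^\circ$ over $L$. Let $\sigma_i$ restrict to a uniformizer of $\Phi$ at $p_i$, chosen in the same way for all $i$. For a finite set $I$ of indices put
$$N_i=jP\otimes^L\mathcal O_{U,p_i}/(\tau^n,\sigma_i),\qquad P_I=\operatorname{fib}\Big(P\to\bigoplus_{i\in I}N_i\Big).$$
Let $R_I\subset\mathcal S$ be the image of $\operatorname{Hom}(P_I,P)$, and write $R_i=R_{\{i\}}$. By Lemma 4.2 the sequence
$$\operatorname{End}(P)\to\operatorname{Hom}(P_I,P)\to\bigoplus_{i\in I}\operatorname{Hom}(N_i,P[1])\to0$$
is exact. This has two consequences.

(a) *Every simple principal part of $\Lambda^\circ$ at $p_i$ is realized by an element of $R_i$, which is regular on $\Phi^\circ\setminus\{p_i\}$.* Indeed, for a local endomorphism $\gamma$ of $F$, the map $\gamma/\sigma_i$ defines a morphism $jP_{\{i\}}\to jP$ near $p_i$. A global morphism with the same image in $\operatorname{Hom}(N_i,P[1])$ differs from it by a local endomorphism of $jP$.

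(b) *For distinct indices, $R_{i_1}\cdots R_{i_s}\subset R_{i_1}+\dots+R_{i_s}$.* Indeed, a morphism $P_I\to P$ induces a morphism $P_{I\cup\{i\}}\to P_{\{i\}}$ for $i\notin I$. So the product lies in $R_{\{i_1,\dots,i_s\}}$, which equals the sum by the exact sequence.

Let $\mathcal O_\Sigma$ be the semilocal ring of $\Phi_L$ at $\Sigma$, and fix an $\mathcal O_\Sigma$-lattice $\mathcal R_\infty\subset\mathcal S$. All the $R_i$ arise by base change from one finite-dimensional space, so their poles along $\Sigma$ are uniformly bounded.

Let $\mathcal R_l$ be spanned by the products $\mathcal R_\infty R_{i_1}\cdots R_{i_s}$, where $s\geq0$ and the indices are distinct and at least $l$. By (b), the $\mathcal R_l$ are lattices. They decrease and contain $\mathcal R_\infty$, so they stabilize at a lattice $\mathcal R$. For large $i$ we have
$$\mathcal RR_i=\mathcal R_{i+1}R_i\subset\mathcal R_i=\mathcal R.$$
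Thus almost all $R_i$ lie in the right order of $\mathcal R$, and hence in one maximal $\mathcal O_\Sigma$-order. Gluing it to $\Lambda^\circ$ gives a maximal order $\Lambda$ on $\Phi_L$.

By (a) and Serre duality, every section of $\Lambda^\vee\otimes\omega_\Phi$ vanishes at almost all $p_i$. Therefore $H^1(\Lambda)=0$ and $\chi(\Lambda)>0$. As $L/k(B)$ is regular, the residues of $\alpha$ keep their orders on $\Phi_L$. If $r$ is the degree of $\mathcal S$, then 2.5 and Riemann–Roch give
$$0<\chi(\Lambda)=-\frac{r^2}{2}\,(K_X+\Delta_X)\cdot\Phi.\qquad∎$$

## 5. Kronecker modules from general points

In this section and the next we assume that we are in the nondegenerate case. We use the terminology of the appendix.

**5.1.** Let $Y=(y_1,\dots,y_N)$ be general points of $U$, and choose positive integers $a,b$ with $a=tbN$. Put
$$S=E^{\oplus a},\qquad T=\bigoplus_i\operatorname{cone}\big(V_{y_i}^{>0}\otimes E\to u_{y_i}\big)^{\oplus b},\qquad \mathcal V=\operatorname{Hom}\Big(k^a,\bigoplus_i(V^0_{y_i})^b\Big).$$
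Each element of $\mathcal V$ gives a morphism $S\to T$. So $M=(H^0jS,H^0jT)$ is a family of Kronecker modules over $U$ with arrow space $\mathcal V$. Its arrows land in the subsheaf $\bigoplus_i\mathcal N|_{U\times\{y_i\}}^{\oplus b}$ of $H^0jT$.

On $U'$ it has the subquotient
$$M^Y=\Big((G_h/G_{h-1})^a,\ \bigoplus_i\big(\mathcal J(G_h)/\mathcal J(G_{h-1})\big)|_{U'\times\{y_i\}}^{\oplus b}\Big).$$

**Lemma 5.2.** *Let $N$ be large and $Y$ general. Let $x\in U'$ be any point such that all pairs $(x,y_i)$ are good. Then the submodules of minimal defect in $\big((E^0_x)^a,\bigoplus_i\mathcal N(x,y_i)^b\big)$ are exactly those generated by $G^a$ with $G$ extremal. In particular, $M^Y_x$ is stable.*

*Proof.* A subspace of $(E^0_x)^a$ generates the same target as $G^a$, where $G$ is the span of its components. The submodule generated by $G^a$ has defect $bN\phi(G)$, where
$$\phi(G)=\frac1N\sum_id_{x,y_i}(G)-t\dim G.$$
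For extremal $G$ we have $\phi(G)=\mu$ by Lemma 3.5.

Let $c$ be the dimension of the variety of pairs $(x,G)$. For each pair, the points $y$ with $d_{x,y}(G)\neq d_x(G)$ lie on a curve. A dimension count shows that, for general $Y$, no pair has more than $c$ such points among the $y_i$.

For non-extremal $G$, the number $d_x(G)-t\dim G$ exceeds $\mu$ by at least a fixed positive amount. The exceptional indices lower $\phi(G)$ by $O(1/N)$, uniformly in $(x,G)$. So $\phi(G)>\mu$ for large $N$.

The last assertion holds because no extremal subspace lies strictly between $G_{h-1}$ and $G_h$. ∎

**Proposition 5.3.** *For suitable $N,a,b$ and general $Y$, there is a dense open subset of $U'$ on which the modules $M^Y_x$ are stable and each isomorphism class occurs only finitely often.*

*Proof.* Take $Y$ as in Lemma 5.2 and a point $y'\in U'$ over $y_1$. The source of $M^Y$ is locally free. The target is torsion free, and we replace it by its locally free double dual. For $f\in\mathcal V\otimes\operatorname{Mat}_n$ the determinants $\det M^Y(f)$ are then sections of a line bundle.

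All of them vanish at $y'$. Indeed, by (2), $\lambda$ induces a nonzero functional at $y'$ on the original target, and this functional kills the images of all arrows.

On the other hand, in the nondegenerate case all pairs $(x,y_i)$ are good for $x$ in a punctured neighbourhood of $y'$. By Lemma 5.2 and A.1, for suitable $n$ the point $y'$ is an isolated common zero of the determinants. So the field $L_Y\subset k(U')$ generated by their ratios contains a function which is indeterminate at $y'$.

Now take two general tuples $Y_1,Y_2$, and use $Y=Y_1\cup Y_2$ with $a$ doubled. Block diagonal matrices show that $L_Y$ contains $L_{Y_1}$ and $L_{Y_2}$.

Suppose that $L_Y$ has transcendence degree one. Then all its nonconstant elements have the same points of indeterminacy, namely those of the rational map to its smooth projective curve. But a fixed nonconstant element of $L_{Y_2}$ is defined at the points over the general tuple $Y_1$. This is a contradiction.

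So $L_Y$ has transcendence degree two. The ratios of determinants depend only on the isomorphism class of $M^Y_x$, and the assertion follows. ∎

## 6. The global picture

**6.1.** Fix $Y$ as in Proposition 5.3. Over $k(U)$, let $M_-\subset M_+\subset M$ be the smallest and the largest submodule of minimal defect. Then $M_0=M_+/M_-$ is semistable.

By Lemma 5.2 there is a Jordan–Hölder factor $M_1$ of $M_0$ over $k(U)$ which has $M^Y$ as a geometric factor. All geometric factors of $M_1$ are conjugate. Thus, on a dense open subset of $U$:
$$\text{a given stable module is a factor of only finitely many fibres of }M_1.\tag{5}$$

Choose $n$ sufficiently divisible for A.1, and for A.2 applied to $M_-$ and $M/M_+$. Put $\mathcal V_n=\mathcal V\otimes\operatorname{Mat}_n$. Let $X$ be a smooth projective surface birational to $U$ which resolves the rational map given by the reduced norms $\det M_1(f)$, $f\in\mathcal V_n$. Let $\Lambda$ be a maximal order on $X$ which agrees generically with $\mathcal A$.

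**Lemma 6.2.** *The module $M_1$ extends to a pair $(A,B)$ of reflexive $\Lambda$-modules with $\mathcal VA\subset B$, such that the divisors $C_f=\{\det M_1(f)=0\}$ have no common point on $X$.*

*Proof.* Start with any extension. By the choice of $X$, it suffices to remove the fixed components.

Let $D$ be a fixed component. At its generic point, the reduction of $(A,B)$ modulo $\operatorname{rad}\Lambda$ has defect zero and is not semistable, by 2.5 and A.1. Replace $(A,B)$ by the preimage of a submodule of negative defect. This shrinks $B$ by a greater length than $A$, so it lowers the multiplicity of $D$ in every $C_f$. The multiplicities stay nonnegative, so the process stops. ∎

**6.3.** Choose a dense affine open $U_1\subset U\setminus Y$, identified with an open subset of $X$, on which the following hold:

- $jS$ and $jT$ have locally free cohomology;
- all the above filtrations are filtrations by subbundles;
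- $(A,B)$ agrees with the subquotient $M_1$, and (5) holds;
- the conclusion of A.2 holds in every fibre.

Let $f,f'\in\mathcal V_n$ be general. Write $C=C_f$ and $C'=C_{f'}$, and let $F,F'$ be the cokernels of $f,f':A^n\to B^n$.

The divisor $C$ is nef by Lemma 6.2. It is nonzero, because the ratios of determinants of $M^Y$ are not all constant. No component of $C$ lies in $X\setminus U_1$, and $C\cap C'$ is a finite subset of $U_1$.

By A.2, the map $M_-(f)$ is surjective and $(M/M_+)(f)$ is injective outside finitely many points of $U_1$. The curve $C'$ avoids these points, and the same holds with $f$ and $f'$ exchanged. Finally, $\det M_0(f)$ and $\det M_0(f')$ have no common component in $U_1$.

**Lemma 6.4.** *The natural map $\mathcal V_n\to\bigoplus_{p\in C\cap C'}\mathcal Ext^1(F',F)_p$ is surjective. The same holds with $F$ and $F'$ exchanged.*

*Proof.* Let $P,P'\in\mathcal T$ be the cones of $f,f':S^n\to T^n$. They are of the form considered in Lemma 3.3, with $W$ and $W'$ in degrees $\ge0$, with kernel in degree $0$, and with cokernel in degrees $\le0$. So every point class $P'\to P[1]$ at a point of $U_1$ is given by some $g\in\mathcal V_n$.

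Let $F_0,F_0'$ be the cokernels of $M_0(f)$ and $M_0(f')$, and let $p\in C\cap C'$. Near $p$, the complex $M(f)$ is a direct summand of $jP$. It splits into its three graded pieces, because $M_-(f)$ is split surjective and $(M/M_+)(f)$ is split injective. So $F_0$ is a local direct summand of $jP$, and likewise $F_0'$ is one of $jP'$.

By Lemma 2.4, any element of $\mathcal Ext^1(F_0',F_0)_p$ is therefore induced by some $g\in\mathcal V_n$ which induces zero at the other points of $C\cap C'$.

It remains to pass from $M_0$ to $M_1$. On pure sheaves supported on our two curves, $\mathcal Ext^1(-,-)_p$ is exact in both arguments. So the Jordan–Hölder filtration of $M_0$ induces a bifiltration of $\mathcal Ext^1(F_0',F_0)_p$, with $\mathcal Ext^1(F',F)_p$ as one graded piece. If a local map from the source to the target of $M_0^n$ preserves the filtration, its class thus determines the class which it induces on $M_1$.

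Every element of $\mathcal Ext^1(F',F)_p$ is induced by such a local map, and every $g\in\mathcal V_n$ preserves the filtration. The assertion follows. ∎

From here on the category $\mathcal T$ plays no further role. Local homomorphisms and extensions are taken over $\Lambda$ unless stated otherwise.

**Lemma 6.5.** *We have $H^1(X,\mathcal Hom(B,F))=0$ and $H^1(X,\mathcal Ext^1(F,B))=0$.*

*Proof.* The curve $C$ avoids the finitely many points at which $A$ or $B$ is not locally projective. So there is an exact sequence
$$0\to\mathcal Hom(B^n,F)\xrightarrow{\,f'\,}\mathcal Hom(A^n,F)\to\mathcal Ext^1(F',F)\to0.$$
By Lemma 6.4, $f'$ induces an isomorphism on $H^1$. Hence the Kronecker module
$$\mathbf H=\big(H^1(\mathcal Hom(A,F))^*,\ H^1(\mathcal Hom(B,F))^*\big)$$
is semistable.

By Serre duality on $C$, the module $\mathbf H$ embeds into the sections of $F^D\otimes M_1$ over $C\cap U_1$, where $F^D=\mathcal Hom_{\mathcal O}(F,\omega_C)$ is pure. Filter $F^D$ by sheaves on the reduced components of $C$. If $\mathbf H\ne0$, the first graded piece on which it is nonzero yields nonzero morphisms $\mathbf H\to(M_1)_x$ for infinitely many $x$. Each of these fibres then shares a stable factor with $\mathbf H$, contrary to (5). So $\mathbf H=0$.

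For the second assertion we use
$$0\to\mathcal Ext^1(F,A^n)\xrightarrow{\,f'\,}\mathcal Ext^1(F,B^n)\to\mathcal Ext^1(F,F')\to0$$
and argue in the same way with the dual of $M_1$. ∎

**Proposition 6.6.** *We have $(K_X+\Delta_X)\cdot C<0$.*

*Proof.* Let $r$ be the rank of $B^n$, and put $\mathcal G=\mathcal Hom(B^n,F)$ and $\mathcal G'=\mathcal Ext^1(F,B^n)$. The sheaf $\mathcal G$ has a nonzero section, so Lemma 6.5 gives $\chi(\mathcal G)+\chi(\mathcal G')>0$.

Since $c_1(\mathcal G)=rC$, Serre duality gives
$$\chi(\mathcal G)+\chi\big(\mathcal Ext^1_{\mathcal O}(\mathcal G,\mathcal O)\big)=-rK_X\cdot C.$$
The reduced trace maps the presentation $\mathcal Hom(B^n,B^n)\to\mathcal Hom(A^n,B^n)$ of $\mathcal G'$ into the dual of the presentation $\mathcal Hom(B^n,A^n)\to\mathcal Hom(B^n,B^n)$ of $\mathcal G$. This embeds $\mathcal G'$ into $\mathcal Ext^1_{\mathcal O}(\mathcal G,\mathcal O)$, with cokernel supported on $C\cap\operatorname{supp}\Delta_X$.

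The curve $C$ meets each component $D$ of $\Delta_X$ only in general points. There we identify $A^n$ with $B^n$ and apply 2.5 to $\Lambda_1=\mathcal End(B^n)$. The cokernel in question is that of multiplication by $f$ on $\Lambda_1^\vee/\Lambda_1$. On each of the $e_D-1$ layers, this multiplication has determinant $(\det f|_D)^{r/e_D}$. Hence the cokernel has total length $r\Delta_X\cdot C$, and
$$0<\chi(\mathcal G)+\chi(\mathcal G')=-r(K_X+\Delta_X)\cdot C.\qquad∎$$

## 7. The main theorem

**Theorem 7.1.** *Let $U$ be a smooth irreducible affine surface over an algebraically closed field $k$, and let $\alpha$ be a Brauer class on $U$ whose order is invertible in $k$. If $(U,\alpha)$ has a model with a full exceptional sequence, then $\kappa(U,\alpha)=-\infty$. In particular, $U$ is birationally ruled.*

*Proof.* By Proposition 4.4 or Proposition 6.6, there is a smooth projective $X$ birational to $U$ on which $K_X+\Delta_X$ is negative on a nef class. So neither $K_X+\Delta_X$ nor $K_X$ is pseudo-effective. By the classification of surfaces, $X$ is birationally ruled. ∎

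**Corollary 7.2.** *A smooth projective surface $X$ over a perfect field which has a full exceptional sequence is rational.*

*Proof.* Over the algebraic closure, $X$ is birationally ruled by Theorem 7.1. Its Grothendieck group, and hence its Picard group, is finitely generated. So the base of the ruling has genus zero. By Vial [Via17], a geometrically rational surface over a perfect field with a numerically exceptional sequence of maximal length is rational. ∎

**Corollary 7.3.** *Let $X$ be a smooth projective surface over $k$ which is not birationally ruled. Let $\mathcal T=\langle\mathcal D,D^b(X)\rangle$ be a proper dg category with a full exceptional sequence. Then the image of $\mathcal D$ under the left adjoint $\mathcal T\to D^b(X)$ of the inclusion is not supported on a proper closed subset.*

*Proof.* Otherwise the left adjoint, followed by restriction to an affine open subset disjoint from the support, would make $\mathcal T$ a model. ∎

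## 8. Some remarks on the hypotheses

**8.1.** Both bijections in the definition of a model are needed. Efimov [Efi23] shows that a smooth proper dg category embeds admissibly into one with a full exceptional sequence if the class of its diagonal lies in the image of $K_0\otimes K_0$. This applies to a Barlow surface. Each of the two adjoints of the embedding satisfies one of our two conditions.

**8.2.** The conclusion concerns the function field and the Brauer class, and says nothing about the Serre functor of the model. For instance, a product of two orbifold lines with weights $(2,3,7)$ has a full exceptional sequence and an ample canonical class.

**8.3.** For an arbitrary model we have shown that $U$ is ruled. We do not know whether it must be rational, as it is in Corollary 7.2. We also do not know whether a variety of higher dimension must be uniruled if it has a model with a full exceptional sequence. Sections 3 and 5 suggest a way to produce moving divisors in any dimension. Lemma 6.4, however, depends on the fact that two divisors meet in points.

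## Appendix: Kronecker modules

A *Kronecker module* with arrow space $\mathcal V$ is a pair $M=(M^s,M^t)$ of finite-dimensional vector spaces with a map $\mathcal V\otimes M^s\to M^t$. Its *defect* is $\dim M^t-\dim M^s$.

A module is *semistable* if it has defect zero and no submodule of negative defect. The semistable modules form an abelian category of finite length, whose simple objects are called *stable*.

Every module has a smallest submodule $M_-$ and a largest submodule $M_+$ of minimal defect. They are terms of the Harder–Narasimhan filtration, so their formation commutes with field extensions. Nonzero quotients of $M_-$ have negative defect, and nonzero submodules of $M/M_+$ have positive defect.

An element $f\in\mathcal V\otimes\operatorname{Mat}_n$ defines a linear map $M(f):(M^s)^n\to(M^t)^n$.

**A.1** ([DW00], [FR04]; see [IQS15]). *Over an infinite field, let $n$ be sufficiently divisible in terms of the dimensions of $M$ and $\mathcal V$. Then for general $f$,*
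$$\operatorname{rk}M(f)=n\Big(\dim M^s+\min_{M'\subset M}\operatorname{defect}M'\Big).$$
*In particular, $M$ is semistable if and only if some $M(f)$ is invertible.*

**Lemma A.2.** *Suppose that all nonzero quotients of $M$ have negative defect. Then for sufficiently divisible $n$, the set of $f$ for which $M(f)$ is not surjective has codimension at least two. Dually, if all nonzero submodules have positive defect, the same holds for injectivity.*

*Proof.* Choose $l$ such that $l\dim Q^s\ge(l+1)\dim Q^t$ for all quotients $Q$ of $M$. Apply A.1 to the module $((M^s)^l,(M^t)^{l+1})$ with arrow space $\mathcal V\otimes\operatorname{Hom}(k^l,k^{l+1})$. We find that, for sufficiently divisible $n$ and general $f$, the map $M(f)$ stays surjective when any one column of $f$ is deleted.

So for each column of $f$ there is a nonzero maximal minor of $M(f)$ which does not involve that column. The equation of an irreducible hypersurface in the non-surjective locus would divide all these minors. It would therefore be constant, which is impossible. The second statement follows by duality. ∎
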